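\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathbb{E}}
\newcommand\QF{\mathsf{Q}}
\DeclareMathOperator{\irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}

\title{Generalized DFTs with exponent $29/28$ for all finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every finite group $G$ has a generalized Discrete Fourier Transform (DFT) that can be computed with $O(|G|^{29/28+\epsilon})$ arithmetic operations, for any $\epsilon>0$. The previous exponent for all finite groups was Umans's $\omega/2$, for which the best bound on matrix multiplication gives $9/8$.
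\end{abstract}

\section{Introduction}

Let $G$ be a finite group, and choose a basis for each of its irreducible complex representations. The resulting {\em generalized DFT} is the linear map
\[f=\sum_{g\in G}f_g\,g\;\longmapsto\;\bigoplus_{\rho\in\irr(G)}\rho(f),\]
which has $|G|$ inputs and $|G|$ outputs. We measure its cost in the non-uniform arithmetic circuit model. As usual \cite[Ch.~13]{BCS}, the complexity of $G$ is the least cost over all choices of bases. The main conjecture in the area is that this complexity is $|G|^{1+o(1)}$.

Umans \cite{U} proved the bound $O(|G|^{\omega/2+\epsilon})$ for all $G$, where $\omega$ is the exponent of matrix multiplication. The recent bound $\omega\le 9/4$ \cite{O1} turns this into exponent $9/8=1.125$. A matching lower bound on $\omega$ has been announced \cite{O2}, so further progress should not be expected from that direction.

In this paper we obtain exponent $29/28<1.036$ for all finite groups (Theorem \ref{thm:main}). The result is unconditional, but it does not reach the conjectured exponent one. Unlike Umans's algorithm, ours chooses its bases. This is unavoidable, because exponent $\omega/2$ is optimal for worst-case bases (Proposition \ref{prop:worst}).

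The algorithm arranges for every dense matrix to be applied to many more vectors than it has rows, and then uses rectangular matrix multiplication. After a reduction to quasisimple groups, such an arrangement can usually be found inside parabolic subgroups. The Suzuki and Ree groups are the difficult cases. For them we first convert a function on $G$ into many functions that are invariant on both sides under a unipotent subgroup. For ${}^2B_2(q)$ and ${}^2G_2(q)$ this conversion uses operators from outside the subgroup structure, namely Fourier transforms on the natural modules $\F_q^4$ and $\F_q^7$.

\subsection{Past and related work}

Recursion along subgroups, and the use of Clifford theory in it, go back to Beth \cite{Beth} and Clausen \cite{Cl}. Nearly-linear algorithms are known for symmetric groups \cite{Cl} and supersolvable groups \cite{Baum}. A recent preprint \cite{QL} gives them for solvable groups and $SL_2(q)$. Our reduction needs control over automorphisms as well, so we include short treatments of the known cases that it uses. The use of Schur's lemma to obtain block structure in adapted bases is central to the work of Maslen and Rockmore \cite{MR}.

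The closest work is that of Hsu and Umans \cite{HU} and Umans \cite{U}. From the former we take the idea of working on a product of two subgroups and covering $G$ by its translates. Lemma \ref{lem:tensor} is a version of the triple subgroup reduction of the latter that does not require normality. The rectangular multiplication bound is due to Uzna\'nski \cite{Uz}, who builds on \cite{O1}. Like \cite{U}, we use the classification of finite simple groups.

\section{Preliminaries}

An operation is an addition, a subtraction, or a multiplication by a constant. Copying and permuting are free. We write $X\lesssim Y$ if there are universal constants $c_\epsilon$ with $X\le c_\epsilon|G|^\epsilon Y$ for all $\epsilon>0$, where $G$ is the group whose DFT is being computed. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. Finitely many groups may always be ignored.

Let $\gamma_0\in[0,1]$ be the infimum of the numbers $x$ such that all finite groups have complexity $O(|G|^{1+x})$, and put
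\[\gamma=\max\{1/28,\;5\gamma_0/8\}.\]
Our goal is to prove $\gamma_0\le\gamma$. Call a computation {\em cheap} if it takes $\lesssim|G|^{1+\gamma}$ operations, and call a group {\em small} if its order is $\lesssim|G|^{5/8}$.

\subsection{Bases and generalized DFTs}

A representation $\rho$ acts on a space $V_\rho$ of dimension $d_\rho$. For $H\le G$, the idempotent $e_H=|H|^{-1}\sum_{h\in H}h$ projects onto the fixed space $V_\rho^H$. A {\em basis for $G$} is a choice of basis in each irreducible $V_\rho$. It is {\em $H$-adapted} if all restrictions to $H$ are block-diagonal with irreducible blocks, and equivalent blocks are equal. It then {\em lies over} a basis for $H$, and every basis for $H$ arises in this way. In intermediate steps we allow DFTs that use one basis for the rows and another for the columns.

We use two standard facts \cite[Ch.~13]{BCS}. The DFT of an abelian group of order $n$, which we call an FFT, costs $O(n\log n)$. An inverse DFT costs at most $|G|$ more than the DFT in the same basis.

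The next observation, proved by a standard differentiation argument, explains why we choose our bases. It is not used later.

\begin{proposition}\label{prop:worst}
The group $G=\F_q\rtimes\F_q^*$ has a basis in which the DFT costs $\Omega(|G|^{\omega/2})$.
\end{proposition}
\begin{proof}
Suppose that the cost is at most $s$ in every basis. As $G$ has an irreducible representation of degree $q-1$, every map $X\mapsto AXA^{-1}$ on matrices of that size costs $O(s)$. So does $X\mapsto AX$ for every invertible $A$ of size $n=\lfloor(q-1)/2\rfloor$. One circuit graph, with $O(s)$ variable edge weights, then serves a Zariski dense set of $A$. Thus the variety of weights for which this graph computes a map in $\mathcal L=\{X\mapsto AX\}$ dominates $\mathcal L$, and at some point the differential is onto. The derivative of the circuit's matrix with respect to one weight has rank at most one. Hence $\mathcal L$ lies in the span of $O(s)$ rank one maps. This bounds the tensor rank of $n\times n$ matrix multiplication, which is at least $n^\omega$.
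\end{proof}

\subsection{Block steps}

\begin{theorem}[Uzna\'nski \cite{Uz}; see also \cite{ABZ}]\label{thm:rect}
The exponent of multiplying an $n\times n$ matrix by an $n\times n^k$ matrix is $2$ for $0\le k\le 1/2$, and is at most $1+k+1/(4k)$ for $k\ge1/2$.
\end{theorem}

Consequently a fixed $n\times n$ matrix can be applied to $m$ vectors at cost at most
\begin{equation}\label{eq:rect}
c_\epsilon(nm)^\epsilon\max_{0\le s\le1}n^{1+s}m^{1-s^2}.
\end{equation}
For uniformity in $k=\log m/\log n$, round $k$ up to a multiple of $\epsilon/2$ when $k\le1/\epsilon$, and use the trivial algorithm otherwise.

\begin{definition}
A {\em block step} applies, for each $i$, a fixed matrix with at most $n_i$ rows and columns to $m_i$ vectors, where $\sum_in_im_i\lesssim|G|$. Given $q,D$ with $|G|\approx q^D$, the step has {\em type $(a,b)$} if $\sum_in_i^2\lesssim q^{D+a-b}$, and either $\max_i n_i\lesssim q^a$ or $\max_i m_i\lesssim q^b$.
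\end{definition}

\begin{lemma}\label{lem:block}
A block step of type $(a,b)$ costs $\lesssim|G|q^{a^2/(4b)}$. In particular, it is cheap if $7a^2\le bD$.
\end{lemma}
\begin{proof}
Restricting $s$ in (\ref{eq:rect}) to $O(\log|G|)$ equally spaced values loses only a constant factor. It therefore suffices to bound $\sum_in_i^{1+s}m_i^{1-s^2}$ for each fixed $s$. We have
\[n^{1+s}m^{1-s^2}=(nm)^{1-s^2}(n^2)^{s^2}\,n^{s-s^2}=(nm)^{1-s}(n^2)^{s}\,m^{s-s^2}.\]
Apply H\"older's inequality to the first form if the $n_i$ are bounded, and to the second if the $m_i$ are. Either way the sum is $\lesssim q^{D+as-bs^2}\le q^{D+a^2/(4b)}$.
\end{proof}

\begin{corollary}\label{cor:small}
A block step with $\sum_in_i^2\lesssim|G|^{5/8}$ is cheap. If $H$ is small, then it is cheap to perform $\lesssim|G|/|H|$ many copies of any one DFT, inverse DFT, or change of basis over $H$.
\end{corollary}
\begin{proof}
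Such a step has type $(5D/16,11D/16)$, and $7\cdot25\le11\cdot16$. The changes of basis are block steps with $\sum n_i^2=\sum_\sigma d_\sigma^2=|H|$. In the best basis, the DFTs and their inverses cost $\lesssim|G||H|^{\gamma_0}\lesssim|G|^{1+\gamma}$ in total.
\end{proof}

\subsection{Basic character estimates}

Let $H,K$ be subgroups of a finite group $\Gamma$. For $\sigma\in\irr(H)$ and $\tau\in\irr(K)$, the $d_\sigma\times d_\tau$ matrices form an irreducible $(H,K)$-bimodule. Its multiplicity in $\C[\Gamma]$ is $n_{\sigma\tau}=\langle\Ind_H^\Gamma\sigma,\Ind_K^\Gamma\tau\rangle$. Let $\pi_H$ be the permutation character on $\Gamma/H$, and let $c(\Gamma)$ be the largest order of the centralizer of a nonidentity element.

\begin{lemma}\label{lem:count}
With $C$ ranging over the conjugacy classes of $\Gamma$:
\begin{enumerate}
\item[(a)] $n_{\sigma\tau}^2\le[\Gamma:H][\Gamma:K]$, and $\sum_{\sigma,\tau}n_{\sigma\tau}^2=\sum_C\pi_H(C)\pi_K(C)$.
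\item[(b)] If $K=H$, then
\[\sum_{\sigma,\tau}\Big(n_{\sigma\tau}-\frac{d_\sigma d_\tau|\Gamma|}{|H|^2}\Big)^2=\sum_{C\ne1}\pi_H(C)^2\le|H\backslash\Gamma/H|\,c(\Gamma).\]
\item[(c)] $|H\backslash\Gamma/H|\le|\Gamma|/|H|^2+c(\Gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Frobenius reciprocity gives $n_{\sigma\tau}d_\tau\le[\Gamma:H]d_\sigma$ and the symmetric inequality; multiply them. A pair $(h,k)$ fixes $|C_\Gamma(h)|$ elements of $\Gamma$ if $h$ and $k$ are conjugate, and none otherwise. Taking the norm of this character gives the identity in (a). Omitting the pair $(1,1)$ gives the identity in (b), and averaging the character gives (c). The inequality in (b) follows from $\sum_C\pi_H(C)^2|C|/|\Gamma|=|H\backslash\Gamma/H|$.
\end{proof}

\subsection{Groups of Lie type}

With finitely many exceptions, the universal cover of a nonabelian simple group is either $2.A_n$ or a simply connected group $G$ of Lie type over $\F_q$. See \cite{Car} for the structure of the latter. Let $D$ and $r$ be the dimension and rank of the algebraic group, both halved for the Suzuki and Ree groups, and let $\nu=(D-r)/2$. Let $B=UT$ be a Borel subgroup. Since $2^{O(r)}\lesssim1$, we have
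\[|G|\approx q^D,\qquad|B|\approx q^{\nu+r},\qquad[G:B]\approx q^\nu.\]
Unless $G=SL_2(q)$, we have $3r\le2\nu$, and so {\em $B$ is small}. We use two published estimates.
\begin{itemize}
\item The number of conjugacy classes satisfies $k(G)\le27.2\,q^r$ \cite{FG}. Apply this to the factors of a Levi subgroup $L$, and use $k(L)\le[L:L']k(L')$ for their product $L'$. This gives $k(L)\lesssim q^r$.
\item Except for $SL_2(q)$ and finitely many other groups, a noncentral element fixes at most a fraction $4/(3q)$ of the cosets of a proper parabolic subgroup \cite{LS}.
\end{itemize}
Thus, for two proper parabolic subgroups of index $\approx q^u$ in a group with $r\ge2$, Lemma \ref{lem:count}(a) gives
\begin{equation}\label{eq:par}
n_{\sigma\tau}\lesssim q^u,\qquad\sum n_{\sigma\tau}^2\lesssim q^{2u+r-2}.
\end{equation}
We write $\psi$ for the canonical additive character of $\F_q$.

\section{General strategy: reduction to block steps}

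We first reduce to the universal covers of simple groups. Two families of these have nearly-linear algorithms. For each of the others we express the DFT in terms of FFTs, DFTs over small groups, and cheap block steps.

\subsection{The reduction to quasisimple groups}

A {\em twisted group algebra} of $N$ has a basis $(u_x)_{x\in N}$ with $u_xu_y\in\C^*u_{xy}$. It is semisimple, so it too has DFTs. An automorphism is {\em graded} if it permutes the lines $\C u_x$.

\begin{definition}\label{def:over}
A twisted group algebra of $N$ has {\em overhead} $\kappa$ if its irreducible matrix representations $\sigma$ can be chosen so that:
\begin{enumerate}
\item[(i)] the DFT costs at most $\kappa|N|$;
\item[(ii)] for every graded automorphism $a$ there are matrices $J_\sigma$ such that each $J_\sigma^{-1}(\sigma\circ a)J_\sigma$ is one of the chosen representations, and $(X_\sigma)_\sigma\mapsto(X_\sigma J_\sigma)_\sigma$ costs at most $\kappa|N|$.
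\end{enumerate}
\end{definition}

For a perfect group $G$, the graded automorphisms of $\C[G]$ are just the automorphisms of $G$. For an inner automorphism, the map in (ii) is an inverse DFT followed by a translation and a DFT. So we will only need to check (ii) modulo inner automorphisms.

\begin{theorem}[quasisimple reduction]\label{thm:qs}
Suppose that $\C[G]$ has overhead $\lesssim|G|^\gamma$ whenever $G$ is the universal cover of a nonabelian simple group. Then $\gamma_0\le\gamma$.
\end{theorem}
\begin{proof}
We compute a DFT for any twisted group algebra $A$ of any finite group $G$. Let $N$ be a minimal normal subgroup, with subalgebra $A_N$. We first show that $A_N$ has overhead $\lesssim|G|^\gamma$.

Suppose that $N$ is abelian. Define a pairing by $u_xu_y=\langle x,y\rangle u_yu_x$, and let $N_1$ be a maximal subgroup on which it is trivial. After rescaling, $A_{N_1}$ is $\C[N_1]$. The irreducible representations of $A_N$ are induced from characters of $A_{N_1}$, and have bases of $A_{N_1}$-eigenvectors with distinct characters. In these bases the DFT is an FFT on each coset of $N_1$, followed by scalings.

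A graded automorphism replaces $N_1$ by another such subgroup $N_2$, and $J_\sigma$ is the change between the two eigenbases. Put $N_0=N_1\cap N_2$ and work in one eigenspace of $A_{N_0}$. Up to scalars, the first basis is $(u_yv)_{y\in N_2/N_0}$ and the dual of the second is $(\phi u_x)_{x\in N_1/N_0}$, for an $A_{N_1}$-eigenvector $v$ and an $A_{N_2}$-eigenfunctional $\phi$. The entry $\phi(u_xu_yv)$ equals $\langle x,y\rangle$ up to row and column scalings. So $J_\sigma$ is applied by FFTs, and the overhead is $O(\log|N|)$.

Suppose instead that $N=S^k$, where $S$ is nonabelian simple with universal cover $\hat S$. Since $S$ is perfect, the pairing between different factors is trivial. So $A_N$ is a tensor product of $k$ twisted group algebras of $S$. Each is a summand of $\C[\hat S]$, cut out by a central character. A graded automorphism permutes the tensor factors. On each factor it agrees with an automorphism of $\hat S$ up to a linear character of $\hat S$, which must be trivial. Both tasks in Definition \ref{def:over} can thus be done one factor at a time. The overhead is at most $k|Z(\hat S)|$ times that of $\C[\hat S]$, and $|Z(\hat S)|=O(\log|S|)$.

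Now write $f=\sum_gf_gu_g$, with $f_g\in A_N$ and $g$ running over representatives of $G/N$. Part (ii) gives matrices with $\sigma(u_gxu_g^{-1})=J_{\sigma,g}\,\sigma^g(x)J_{\sigma,g}^{-1}$, where $\sigma^g$ is a chosen representation. It is cheap to compute all the matrices $\sigma(f_g)J_{\sigma,g}$. If $u_gu_h=vu_l$ with $v\in A_N$, then Schur's lemma shows that $J_{\sigma,g}J_{\sigma^g,h}$ is a multiple of $\sigma(v)J_{\sigma,l}$. We have therefore computed an algebra isomorphism
\[A\cong\bigoplus_{\mathcal O}\C^{d_{\mathcal O}\times d_{\mathcal O}}\otimes A_{\mathcal O},\]
where $\mathcal O$ runs over the orbits of $G/N$ on the representations $\sigma$. The algebra $A_{\mathcal O}$ has a basis $(v_{\sigma,g})_{\sigma\in\mathcal O,\,g\in G/N}$. The product $v_{\sigma,g}v_{\sigma',h}$ is a nonzero multiple of $v_{\sigma,gh}$ if $\sigma'=\sigma^g$, and is zero otherwise.

Fix $\sigma_0\in\mathcal O$, with stabilizer $I\le G/N$. For each $\sigma\in\mathcal O$ pick $v_\sigma=v_{\sigma_0,g}$ with $\sigma_0^g=\sigma$, and let $v_\sigma^{-1}$ be its partial inverse. Send $v_{\sigma,g}$ to the matrix with entry $v_\sigma v_{\sigma,g}v_{\sigma^g}^{-1}$ in position $(\sigma,\sigma^g)$. This identifies $A_{\mathcal O}$ with the $|\mathcal O|\times|\mathcal O|$ matrices over a twisted group algebra of $I$, and it only permutes and scales coordinates. Recurse on the matrix entries. The recursion has at most $\log_2|G|$ levels, and the instances on each level have total size at most $|G|$.
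\end{proof}

\subsection{Two families with nearly-linear algorithms}

\begin{proposition}\label{prop:easy}
For $G=2.A_n$ and $G=SL_2(q)$, the algebra $\C[G]$ has overhead $\lesssim1$.
\end{proposition}
\begin{proof}
For $2.A_n$ we follow Clausen's method. Let $G_k$ be the preimage of $A_k$, and take a basis adapted to the whole chain. The odd-order lift of the cycle $(k-2,k-1,k)$ lies in $G_k$ and centralizes $G_{k-3}$. By Schur's lemma its matrices have at most $n^3$ nonzero entries per row. Up to a central factor, every element is a product of $O(n^2)$ such lifts. Splitting into cosets reduces a DFT over $G_n$ to $n$ DFTs over $G_{n-1}$ and $n^{O(1)}|G_n|$ operations, for a total of $n^{O(1)}|G_n|$.

The outer automorphism induced by $(1\,2)$ preserves the chain, so its $J_\rho$ is a change between two bases adapted to the chain. Such a change is a block-diagonal change of the same kind for $G_{n-1}$, times a matrix with at most $n$ nonzero entries per row. By induction it is a product of $n$ such sparse matrices.

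For $SL_2(q)$, let $E$ be $\F_q\times\F_q$ or $\F_{q^2}$, with conjugation $x\mapsto\bar x$. We use the Weil representation on $\C[E]$ \cite[\S4.1]{Bump}. If $c\ne0$, the matrix of $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ has $(x,y)$ entry
\[\pm q^{-1}\psi\big((a\,x\bar x+d\,y\bar y-x\bar y-y\bar x)/c\big),\]
with a sign that depends only on $E$. If $c=0$ the matrix is monomial. Multiplication by the norm one group $E^1$ commutes with this action. The eigenspaces for characters $\theta$ of $E^1$ with $\theta^2\ne1$ are irreducible. The only equivalences among them are between $\theta$ and $\theta^{-1}$, and these are given by conjugation on $E$. At most six irreducible representations remain, and they occur in the eigenspaces with $\theta^2=1$.

Use bases of eigenfunctions supported on single $E^1$-orbits. The matrix of $f$ on $\C[E]$ has $O(q^3)$ entries up to the action of $E^1$. One FFT on $\F_q^3$, in the coordinates $(a/c,d/c,1/c)$, gives the contribution to these entries of the elements with $c\ne0$. The other elements are handled directly in $O(q^3)$ operations. An FFT over $E^1$ for each pair of orbits then gives the matrices on the eigenspaces. Diagonal and field automorphisms are realized by $x\mapsto\xi x$ with $\xi\in E^*$ and by powers of the Frobenius map, and these are monomial in our bases. The remaining representations cost $O(q^3)$ by the trivial algorithm, in both (i) and (ii).
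\end{proof}

From here until Section \ref{sec:together}, $G$ is simply connected of Lie type and is not $SL_2(q)$.

\subsection{The double coset reduction}

Fix bases for groups $H$ and $K$. To {\em decompose} an $(H,K)$-bimodule is to compute an isomorphism onto a direct sum of the standard bimodules of $d_\sigma\times d_\tau$ matrices. By Schur's lemma, a homomorphism between two decomposed bimodules applies one matrix to $d_\sigma d_\tau$ vectors for each pair $(\sigma,\tau)$. The dimensions of this matrix are the two multiplicities. Note that the target of a DFT is already decomposed if its row and column bases lie over the given bases for $H$ and $K$.

\begin{lemma}\label{lem:tensor}
Let $L\to H$ and $L\to K$ be homomorphisms with images $L_1$ and $L_2$. Then $\C[H]\otimes_{\C[L]}\C[K]$ can be decomposed using
\begin{itemize}
\item $[K:L_2]$ DFTs over $H$, with rows in the given basis and columns in an $L_1$-adapted basis,
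\item $[H:L_1][K:L_2]$ inverse DFTs over $L_2$, and
\item $[H:L_1]$ DFTs over $K$, with rows in an $L_2$-adapted basis and columns in the given basis.
\end{itemize}
\end{lemma}
\begin{proof}
Choose the adapted bases so that each $\lambda\in\irr(L)$ that factors through both $L_1$ and $L_2$ has the same matrices in both. They cut the matrices $\sigma(\cdot)$ into column strips and the matrices $\tau(\cdot)$ into row strips, each labeled by some $\lambda$. The tensor product over $L$ of two strips is zero if their labels differ. Otherwise it is the standard bimodule, via matrix multiplication.

Write the input as $\sum_yf_y\otimes y$, with $y$ in a transversal of $L_2\backslash K$. We need $\sum_yF_yK_y$ for each column strip $F_y$ of $\sigma(f_y)$ and each row strip $K_y$ of $\tau(y)$ with the same label. Compute the DFTs of the $f_y$. By Frobenius reciprocity, the strips labeled $\lambda$ have $[H:L_1]d_\lambda$ rows in total. Stack them and cut the stack into squares $F^\lambda_{y,j}$, for $1\le j\le[H:L_1]$. Inverse DFTs give $z_{y,j}\in\C[L_2]$ with $\lambda(z_{y,j})=F^\lambda_{y,j}$ for every common label $\lambda$. The row strips of $\tau(\sum_yz_{y,j}y)$ are the sums $\sum_yF^\lambda_{y,j}K_y$, which contain all the required entries.
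\end{proof}

\begin{lemma}\label{lem:borel}
It is cheap to change the rows or columns of an element of $\bigoplus_\rho\End(V_\rho)$ from one $B$-adapted basis to another. If $G$ has $BN$-rank at least two and is not ${}^2F_4(q)$, the same holds for bases adapted to any two Borel subgroups.
\end{lemma}
\begin{proof}
Each $\beta\in\irr(B)$ occurs $[G:B]d_\beta$ times in $\C[G]$. So by Corollary \ref{cor:small} it is cheap to change the underlying basis for $B$.

Next consider two bases that lie over the same basis for a subgroup $R$. By Schur's lemma, the change between them is a block step whose sizes are the multiplicities $n_{\rho\lambda}$ of $\lambda\in\irr(R)$ in $\rho$. These satisfy $\sum_\lambda n_{\rho\lambda}^2\le[G:R]$ for each $\rho$. For $R=B$ the sum of all their squares is $\lesssim q^{r+\nu}\approx|B|$. This proves the first claim.

Any two Borel subgroups are joined by a gallery of length at most $\nu$. For adjacent ones take $R$ to be their intersection, and use underlying bases that lie over a common basis for $R$. We have $[G:R]\approx q^{\nu+j}$, where $q^j$ is the order of a root subgroup. The step has type $((\nu+j)/2,(3\nu-j)/2)$, so it is cheap if
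\[7(\nu+j)^2\le2D(3\nu-j).\]
This holds when $\nu\ge4j$, because $D\ge2\nu$. The only other groups are $SL_3$, $SU_4$ and $SU_5$. With the largest $j$ they have $(D,\nu,j)=(8,3,1)$, $(15,6,2)$ and $(24,10,3)$, and the inequality holds for each.
\end{proof}

\begin{corollary}\label{cor:aut}
If $G$ has a cheap DFT in a $B$-adapted basis, then $\C[G]$ has overhead $\lesssim|G|^\gamma$.
\end{corollary}
\begin{proof}
Since $B$ is a Sylow normalizer, every automorphism is an inner one times one that preserves $B$. For the latter, the $J_\rho$ form a change between $B$-adapted bases.
\end{proof}

\subsection{The parabolic reduction}

\begin{theorem}\label{thm:par}
If $G$ has $BN$-rank at least two and is not ${}^2F_4(q)$, then it has a cheap DFT in a $B$-adapted basis.
\end{theorem}
\begin{proof}
Let $P\supseteq B$ and $P^-\supseteq B^-$ be opposite parabolic subgroups of index $\approx q^u$. Suppose that their common Levi subgroup $L$ is small, which holds if $u\ge3D/16$.

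We claim that $[G:P]$ DFTs over $P$, with $B$-adapted rows and $L$-adapted columns, are cheap. Since $P=BL$, we have $\C[P]=\C[B]\otimes_{\C[B\cap L]}\C[L]$. Decomposing $[G:P]$ elements of this bimodule is cheap, by Lemma \ref{lem:tensor} and Corollary \ref{cor:small}. A block step finishes the DFTs. At most $k(L)$ classes of $P$ meet $L$, so Lemma \ref{lem:count}(a) bounds its $\sum n_i^2$ by $k(L)[P:B][P:L]\lesssim q^{r+\nu}$. This proves the claim. The same argument applies to $P^-$, with $L$-adapted rows and $B^-$-adapted columns.

A second use of Lemma \ref{lem:tensor} now decomposes $\C[PP^-]=\C[P]\otimes_{\C[L]}\C[P^-]$ cheaply. One {\em final block step}, with parameters $(n_{\sigma\tau},d_\sigma d_\tau)$ for $\sigma\in\irr(P)$ and $\tau\in\irr(P^-)$, gives the DFT of any $f$ supported on $PP^-$. Its rows are $B$-adapted and its columns are $B^-$-adapted.

The same matrices represent $\rho(fg)$, with columns in a basis adapted to $g^{-1}B^-g$. Lemma \ref{lem:borel} converts that basis to the row basis. Since $|PP^-|\approx|G|$, a random choice shows that $\lesssim1$ right translates of $PP^-$ cover $G$. So it remains to choose $P$ for which the final block step is cheap.

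By (\ref{eq:par}), this step has type $(u,D-u-r+2)$. With $x=u/D$, it is cheap if
\[7x^2+x+(r-2)/D\le1.\]
We always have $D\ge r^2+2r$, and hence $(r-2)/D\le3/35$. So $3/16\le x\le7/24$ is sufficient. All choices in Table \ref{tab} lie in this range except the one for $B_2=C_2$. There $x=3/10$ and $r=2$, and the inequality still holds. Two families are missing from the table.

{\em The group $G_2(q)$}, with $D=14$. Let $Z\le B$ be the highest root subgroup, and let $Q_0$ be the unipotent radical of its normalizer. Then $|Q_0|=q^5$ and $Q_0/Z$ is abelian. Let $P$ be the other maximal parabolic subgroup containing $B$, so that $u=5$. It has a normal subgroup $\F_q^2$ that is a natural module for $L\cong GL_2(q)$ and contains $Z$ as a line. Every character of $\F_q^2$ is trivial on some line, so each $\sigma\in\irr(P)$ has nonzero $Z$-fixed vectors. It therefore contains a linear character of $Q_0$, and $d_\sigma\le[P:Q_0]\lesssim q^4$. With (\ref{eq:par}), the final step has type $(4,8)$ and is cheap.

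{\em The group ${}^3D_4(q)$}, with $D=28$. Let $P$ be the normalizer of a long root subgroup $Z$, so that $u=9$. The centralizer of $Z$ is $q^{1+8}\rtimes SL_2(q^3)$, where $q^{1+8}$ is a Heisenberg group, and $c(G)=O(q^{18})$ \cite{DM}. If $\sigma\in\irr(P)$ is trivial on $Z$, then $d_\sigma\le|P/Z|^{1/2}\lesssim q^9$. Each nontrivial character of $Z$ lies under a unique irreducible representation of $q^{1+8}$, of degree $q^4$. So Clifford theory gives $d_\sigma\le(q-1)q^4(q^3+1)$ for the other $\sigma$. As $P^-$ is conjugate to $P$, Lemma \ref{lem:count} gives $\sum n_{\sigma\tau}^2\lesssim[G:P]^2+c(G)\lesssim q^{18}$. The final step has type $(8,18)$ and is cheap.
\end{proof}

\begin{table}[t]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Family & $k$ & $u$ & $D$\\ \hline
$SL_n$, $n\ge3$; $SU_n$, $n\ge4$ even & $\lfloor n/2\rfloor$ & $\lfloor n^2/4\rfloor$ & $n^2-1$\\
$SU_n$, $n=5,7,9$ & $1$ & $2n-3$ & $n^2-1$\\
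$SU_n$, $n\ge11$ odd & $(n-1)/2$ & $(n-1)(n+3)/4$ & $n^2-1$\\
$B_n$, $C_n$, $n\ge2$ & $n$ & $n(n+1)/2$ & $2n^2+n$\\
$D_n$, $n\ge4$ & $n$ & $n(n-1)/2$ & $2n^2-n$\\
${}^2D_4$ & $1$ & $6$ & $28$\\
${}^2D_n$, $n=5,6,7$ & $2$ & $4n-7$ & $2n^2-n$\\
${}^2D_n$, $n\ge8$ & $n-1$ & $(n-1)(n+2)/2$ & $2n^2-n$\\ \hline
$F_4$ & & $15$ & $52$\\
$E_6$, ${}^2E_6$ & & $21$ & $78$\\
$E_7$ & & $33$ & $133$\\
$E_8$ & & $57$ & $248$\\ \hline
\end{tabular}
\caption{The choice of $P$. In a classical group it stabilizes a $k$-dimensional subspace, totally singular if there is a form. In an exceptional group it normalizes a long root subgroup.}
\label{tab}
\end{table}

\subsection{The reduction to invariant functions}

The remaining groups are $SU_3(q)$ and the Suzuki and Ree groups.

\begin{definition}
Let $N$ be normal in $B$. In the {\em $N$-problem} we are given $|N|^2$ elements $f\in e_N\C[G]e_N$, each by one coefficient per double coset. We must compute the matrices of all $\rho(f)$ on the spaces $V_\rho^N$, in a $B$-adapted basis of these spaces that we may choose.
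\end{definition}

For $N=1$ this is the DFT we want. A larger $N$ gives more instances that share the same matrices.

\begin{lemma}\label{lem:cells}
Let $G$ have bounded rank, and let $N\le B$ be normal in a parabolic subgroup $P\supseteq B$. Suppose that $P/N$ is small and $|N\backslash G/P|\lesssim[G:P]/|N|$. Then it is cheap to decompose $|N|^2$ elements of the $(P/N,P/N)$-bimodule $e_N\C[G]e_N$.
\end{lemma}
\begin{proof}
There are $O(1)$ double cosets $PxP$. Each contributes $\C[P/N]\otimes_{\C[L]}\C[P/N]$, where $L=P\cap xPx^{-1}$ maps to the two factors by $l\mapsto lN$ and $l\mapsto x^{-1}lxN$. The indices of the two images count the $N$-orbits on $PxP/P$ and on $Px^{-1}P/P$. So Lemma \ref{lem:tensor} calls for transforms over small groups, of total size $O(|N|^2\,|N\backslash G/P|\,|P/N|)\lesssim|G|$.
\end{proof}

\begin{proposition}\label{prop:su3}
The group $SU_3(q)$ has a cheap DFT in a $B$-adapted basis.
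\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:cells} with $P=B$ and $N=1$. Here $U$ is a Heisenberg group of order $q^3$, and $T$ is cyclic of order $q^2-1$. An irreducible representation of $B$ has degree at most $|T|$ if it is trivial on $Z(U)$, and degree $q(q-1)$ otherwise. By (\ref{eq:par}) with $u=3$, the remaining block step has type $(2,4)$. It is cheap since $D=8$.
\end{proof}

For ${}^2F_4(q)$ we need some subgroups. In Bourbaki's notation for $F_4$, the Steinberg endomorphism exchanges the root subgroups in each of the pairs
\[(2342,1232),\quad(1342,1231),\quad(1242,1221),\quad(1222,1121),\quad(1122,1111).\]
The first $j$ pairs give an abelian subgroup $N_j\le U$ of order $q^j$. Let $P_1,P_2\supseteq B$ be the maximal parabolic subgroups with Levi subgroups $GL_2(q)$ and ${}^2B_2(q)\times\F_q^*$. Their orders are $\approx q^{15}$ and $\approx q^{16}$, so both are small. Orthogonal short root subgroups commute in characteristic two, and the commutator relations (see \cite{Shi}) give the following.
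\begin{itemize}
\item $N_2$ and $N_3$ are normal in $P_1$. The group $N_2$ is the natural module $\F_q^2$, with $B$-invariant line $N_1$.
\item $N_1$ and $N_5$ are normal in $P_2$. The group $N_5/N_1$ is the natural module $\F_q^4$ for ${}^2B_2(q)$, with $B$-invariant plane $N_3/N_1$.
\end{itemize}
We use the following choices of $P$ and $N$, and put $\eta=[G:P]/|N|$. The last four columns hold up to constant factors, and the centralizer orders are from \cite{Suz,Ward,Shi}.
\[\begin{array}{l|ccc|cccc}
G&D&P&N&|P|&|N|&\eta&c(G)\\ \hline
{}^2B_2(q)&5&B&Z(U)&q^3&q&q&q^2\\
{}^2G_2(q)&7&B&Z(U)&q^4&q&q^2&q^3\\
{}^2F_4(q)&26&P_1&N_3&q^{15}&q^3&q^8&q^{15}
\end{array}\]

\begin{lemma}\label{lem:Nprob}
In these three cases $|N\backslash G/N|=O(|G|/|N|^2)$, and the $N$-problem is cheap.
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{lem:count}(c). In each case $c(G)\lesssim\eta^2\lesssim|G|^{5/8}$. Lemma \ref{lem:count}(b) gives $\pi_P(g)\lesssim\eta$ for $g\ne1$, so $|N\backslash G/P|\lesssim\eta$ by Burnside's lemma. Apply Lemma \ref{lem:cells}, with a $B/N$-adapted basis for $P/N$. A block step with parameters $(n_{\sigma\tau},|N|^2d_\sigma d_\tau)$, for $\sigma,\tau\in\irr(P/N)$, finishes the computation. By Lemma \ref{lem:count}(b) and the triangle inequality,
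\[\Big(\sum_{\sigma,\tau\in\irr(P/N)}n_{\sigma\tau}^2\Big)^{1/2}\lesssim\frac{|P/N|\,|G|}{|P|^2}+c(G)^{1/2}\lesssim\eta.\]
So the step is cheap by Corollary \ref{cor:small}.
\end{proof}

It remains to reduce the DFT to these problems. For ${}^2F_4(q)$ we expand along abelian normal subgroups and move the characters into a standard position, as is done for Fourier expansions of automorphic forms.

\begin{theorem}\label{thm:2f4}
The group ${}^2F_4(q)$ has a cheap DFT in a $B$-adapted basis.
\end{theorem}
\begin{proof}
Let $(K,A,N,N')$ be first $(P_2,N_5,N_3,N_1)$ and then $(P_1,N_2,N_1,1)$. In each case we show that the $N'$-problem is cheap if the $N$-problem is.

Let $g_1=1,g_2,\ldots$ represent $K/B$; there are $[N:N']+1$ of them. The conjugates $g_iNg_i^{-1}$ give pairwise complementary subspaces of the natural module $A/N'$. By counting, each nontrivial character of $A/N'$ is trivial on exactly one of them. So for $V=V_\rho$ and $V'=(e_N-e_A)V$,
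\begin{equation}\label{eq:spread}
V^N=V^A\oplus V',\qquad V^{N'}=V^A\oplus\bigoplus_ig_iV'.
\end{equation}

For each input $f$, compute all the elements $f_{ij}=e_Ng_i^{-1}fg_je_N$. To do so, apply an FFT on each orbit of $A\times A$ on $N'\backslash G/N'$. For each $(i,j)$, keep the characters trivial on $g_iNg_i^{-1}\times g_jNg_j^{-1}$, apply an inverse FFT on the quotient, and translate. By Lemma \ref{lem:count}(c), the total cost is
\[\lesssim|N'|^2\big(|N'\backslash G/N'|+[K:B]^2|N\backslash G/N|\big)\lesssim|G|.\]

There are $O(|N|^2)$ elements $f_{ij}$ in all, so $O(1)$ instances of the $N$-problem give their matrices. A $B$-adapted basis respects the first sum in (\ref{eq:spread}), and its translates give a basis of the second. In that basis each block of $\rho(f)$ is a submatrix of some $\rho(f_{ij})$.

Finally, the translates of a block $\beta\in\irr(B)$ of $V'$ form a copy of $\Ind_B^K\beta$ in its standard basis. The $N$-fixed space of this module is $\beta$. By Frobenius reciprocity these modules are therefore irreducible, and inequivalent for distinct $\beta$. Changing to a $B$-adapted basis in each is a block step with $\sum n_i^2\le|K|$, which is cheap.
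\end{proof}

\subsection{The Suzuki and small Ree groups}

Let $G={}^2B_2(q)$, with $\nu=2$, or $G={}^2G_2(q)$, with $\nu=3$. Then $D=2\nu+1$. Put $Z=Z(U)$. The following facts come from the character tables \cite{Suz,Ward} and the standard matrix generators (see \cite{Suz} and \cite[\S3]{Baa}).
\begin{itemize}
\item We have $|U|=q^\nu$ and $|Z|=q$. The group $G$ is the disjoint union of $B$ and the cosets $uwB$ for $u\in U$, where $w$ inverts the cyclic group $T$. The group $T$ acts regularly on $Z\setminus\{1\}$, and hence on the nontrivial characters of $Z$.
\item There are $O(q)$ irreducible representations, each of degree $O(q^\nu)$, and $c(G)=O(q^\nu)$.
\item The natural module $M$ is $\F_q^4$ with a symplectic form, or $\F_q^7$ with a quadratic form. The group $B$ preserves a totally singular subspace $W$ of dimension $\nu$ and has at most five orbits on it. Also $Z$ fixes $W$ pointwise, and $W\cap wW=0$.
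\end{itemize}
Let $M_0$ be the set of the $q^{2\nu}$ singular vectors, which is all of $M$ in the symplectic case. The $q^\nu+1$ translates of $W$ meet pairwise in $0$, so they cover $M_0$. Hence $M_0$ has at most five $G$-orbits, and each is a quotient of $G/Z$. By copying values we get an embedding of left modules
\begin{equation}\label{eq:cone}
\C[M_0]\hookrightarrow(\C[G]e_Z)^5.
\end{equation}
So a fast $G$-map into $\C[M_0]$ produces the invariant functions that Lemma \ref{lem:Nprob} needs. We construct such a map, and then show that a few variants of it retain nearly all of the input.

\subsubsection{Fourier transforms on the natural module}

Call a set of irreducible representations {\em negligible} if its sum $\sum d_\rho^2$ is $O(|G|/q)$. Call a $G$-module {\em thick} if, outside a negligible set, each $\rho$ occurs in it $\Omega(d_\rho/q)$ times. All implied constants are absolute.

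\begin{lemma}\label{lem:thick}
If $|H|=O(q)$, then $\C[G/H]$ is thick. If a thick module embeds in $Y\oplus Y\oplus Y'$ with $\dim Y'=O(|G|/q^2)$, then $Y$ is thick.
\end{lemma}
\begin{proof}
We have $\sum_\rho(\dim V_\rho^H-d_\rho/|H|)^2=|H\backslash G/H|-|G|/|H|^2\le c(G)$. So the $\rho$ with $\dim V_\rho^H<d_\rho/(2|H|)$ have $\sum d_\rho^2\le4|H|^2c(G)=O(q^{\nu+2})$, which is $O(|G|/q)$. For the second claim, fix $\delta>0$. The $\rho$ that occur at least $\delta d_\rho/q$ times in $Y'$ have $\sum d_\rho^2\le q\dim Y'/\delta$.
\end{proof}

In particular $\C[M_0]$ is thick, because some orbit in $M_0$ has stabilizer of order $O(q)$.

\begin{lemma}\label{lem:phi}
There is a $G$-map $\Phi:\C[G/T]\to\C[M_0]$ with thick image and the following property. For $H=1$ and for $H=Z$, it is cheap to apply $\Phi$ to $q|H|$ many $H$-invariant functions, with inputs and outputs stored by one value per $H$-orbit.
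\end{lemma}
\begin{proof}[Proof for ${}^2B_2(q)$]
We use the relation between vectors and quadratic forms in characteristic two (compare \cite{Ing}). Take coordinates $(x,y)\in\F_q^2\times\F_q^2$ in which $W=\{x=0\}$ and $\QF=x\cdot y$ is a $\langle T,w\rangle$-invariant quadratic form polarizing to the symplectic form. The dihedral group $\langle T,w\rangle$ is maximal in $G$ \cite{Suz}, and $|G|$ does not divide $|O_4^+(q)|$. So $\langle T,w\rangle$ is the stabilizer of $\QF$.

Let $\Phi$ send $gT$ to the function $v\mapsto\psi(\QF(g^{-1}v))$. Two forms with the same polarization differ by the square of a linear form $\ell$, and $\psi(\ell^2)=\psi(\ell)$. So this function is $\psi(x\cdot y+\alpha\cdot x+\beta\cdot y)$, with distinct pairs $(\alpha,\beta)$ for distinct forms. Such functions are linearly independent. The image is therefore $\C[G/\langle T,w\rangle]$, which is thick.

After collecting the input into coefficients $F(\alpha,\beta)$, we must compute
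\[\phi(x,y)=\sum_\beta\psi((x+\beta)\cdot y)\sum_\alpha F(\alpha,\beta)\psi(\alpha\cdot x).\]
An element $z\in Z$ acts by $(x,y)\mapsto(x,y+A_zx)$. It fixes $\beta$ and translates $\alpha$ by $A_z^T\beta$ plus a constant. So for invariant input, each $F(\cdot,\beta)$ and each $\phi(x,\cdot)$ is a function on a quotient group of $\F_q^2$. The inner and outer sums are FFTs on these quotients, and all other Fourier coefficients vanish. The total size of the quotients is the number of $H$-orbits on pairs $(\alpha,\beta)$ and on pairs $(x,y)$. Each $z\ne1$ fixes at most $q^3$ pairs of either kind, so this number is $O(q^4/|H|)$. The whole computation costs $O(q^5\log q)$.
\end{proof}

\begin{proof}[Proof for ${}^2G_2(q)$]
Take coordinates $(x,t,y)\in\F_q^3\times\F_q\times\F_q^3$ in which the form is $\QF=x\cdot y+t^2$, the subspace $W$ is $\{x=0,t=0\}$, and $T$ fixes $(0,1,0)$. An element $z\in Z$ acts by
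\begin{equation}\label{eq:z}
(x,t,y)\mapsto(x,\;t+\ell_z(x),\;y+\mu_z(x,t)),
\end{equation}
where $\ell_z,\mu_z$ are linear and $\ell_z\ne0$ for $z\ne1$. The factorization $G_2(q)={}^2G_2(q)\,SL_3(q)$ \cite{HLS} says that $G$ is transitive on the sphere $\{\QF=1\}$. This sphere has $q^6+q^3=[G:T]$ points, so we identify it with $G/T$.

Let $\Gamma=SL_2(q)$ act on $\C[M]$ by the Weil representation attached to $\QF$ \cite{Ger}. This action commutes with $G$. The upper unitriangular group $U_\Gamma$ acts by multiplication by the functions $\psi(b\QF)$, and diagonal matrices act by dilations, up to sign. Let $\varepsilon_1,\varepsilon_0\in\C[U_\Gamma]$ be the idempotents that project onto the functions supported on the sphere and on $M_0$. Let $\Phi$ be an element of $\varepsilon_0\C[\Gamma]\varepsilon_1$ that is nonzero in every $\tau\in\irr(\Gamma)$ in which both idempotents are nonzero.

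Write $\C[M]=\bigoplus_\tau V_\tau\otimes\Theta_\tau$, so that $\C[M_0]=\bigoplus_\tau\varepsilon_0V_\tau\otimes\Theta_\tau$. We always have $\dim\varepsilon_0V_\tau\le2$. Only two $\tau$ have $\varepsilon_0V_\tau\ne0=\varepsilon_1V_\tau$: the trivial one, and one of degree $(q+1)/2$. For these, $\Theta_\tau$ embeds in an eigenspace of the dilations on $\C[M_0]$, and so has dimension $O(q^5)$. Every other $\Theta_\tau$ that occurs in $\C[M_0]$ contributes a copy to the image of $\Phi$. The image is thick by Lemma \ref{lem:thick}.

To apply $\Phi$, pass to $\tilde\phi(x,x',t)=\sum_y\phi(x,t,y)\psi(x'\cdot y)$. This standard partial Fourier transform identifies the $\Gamma$-module $\C[M]$ with $\C[\F_q^{3\times2}]\otimes\C[\F_q]$. The group $\Gamma$ permutes the matrices $X=(x\,|\,x')$ by right multiplication, and acts on functions of $t$ by the Weil representation of $t^2$. By (\ref{eq:z}), $H$ preserves the fiber $\C[\F_q]$ over each $X$ and acts on it monomially. There are four steps.

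{\em Step 1.} For one pair $(x,t)$ in each of the $O(q^4/|H|)$ orbits of $H$, apply an FFT on $\{y:x\cdot y=1-t^2\}$. This set is an affine plane if $x\ne0$. For $x=0$ it is empty unless $t=\pm1$. The cost over all inputs is $O(q^7\log q)$. Every value of $\tilde\phi$ is now a constant multiple of a computed number.

{\em Step 2.} The group $\Gamma$ acts freely on the matrices $X$ of rank two. Choose a basis for the $H$-invariants in the fiber over one point of each orbit, and transport it by $\Gamma$. This identifies the $H$-invariant functions over these $X$ with $\C[\Gamma]^k$, where $k\le\dim\C[M]^H/|\Gamma|=O(q^4/|H|)$. An eigenfunction of $U_\Gamma$ is determined by one fiber in each $U_\Gamma$-orbit. In each such fiber, convert values of $\tilde\phi$ to coordinates in the transported basis. The matrices involved have sizes at most $q$, these sizes sum to $k(q^2-1)$, and each matrix is applied to $q|H|$ vectors. This block step has type $(1,1)$, and is cheap since $D=7$.

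{\em Step 3.} On each copy of $\varepsilon_1\C[\Gamma]$, the map $\Phi$ is the same matrix of size $q^2-1$. It is applied to $O(q^5)$ vectors. The matrices $X$ of rank at most one form the orbit $\{0\}$ and $q^2+q+1$ mutually isomorphic orbits. Over each of these, an eigenfunction of $U_\Gamma$ is determined by $O(q^2)$ values. Ignoring $H$, they require two matrices of size $O(q^2)$, applied to $O(q^4)$ vectors. All of this is cheap by Corollary \ref{cor:small}.

{\em Step 4.} Reverse Steps 2 and 1, with $M_0$ in place of the sphere.
\end{proof}

\subsubsection{Covering the representations}

Fix a nontrivial character of $Z$, and let $e\in\C[Z]$ be its idempotent. It commutes with $U$, and we have an orthogonal decomposition
\begin{equation}\label{eq:weights}
V_\rho=V_\rho^Z\oplus\bigoplus_{h\in T}h\,eV_\rho.
\end{equation}
We take all representations to be unitary, and write $*$ for the adjoint.

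\begin{lemma}\label{lem:cover}
There are $y_1,\ldots,y_l\in e\C[G]e_Z$, with $l=O(\log q)$, such that:
\begin{enumerate}
\item[(a)] $\sum_iy_iV_\rho^Z=eV_\rho$ for all $\rho$ outside a negligible set;
\item[(b)] for $H\in\{1,Z\}$, it is cheap to multiply $q|H|$ elements of $e_H\C[G]e$ on the right by each $y_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e_\chi$ be the idempotent of a character $\chi$ of $T$. Since $ehe=0$ for $h\in T\setminus\{1\}$, we have $ee_\chi e=e/(q-1)$. So right multiplication by $e_T$ embeds $\C[G]e$ in $\C[G]e_T=\C[G/T]$, with codimension $O(|G|/q^2)$. Follow it by $\Phi$ and by (\ref{eq:cone}). The composite has thick image, by Lemma \ref{lem:thick}. It is right multiplication by a tuple $\phi_1,\ldots,\phi_5\in e\C[G]e_Z$, and the multiplicity of $\rho$ in its image is the dimension of $S_\rho=\sum_j\phi_jV_\rho\subseteq eV_\rho$. Hence there is an absolute $\delta>0$ with $(q-1)\dim S_\rho\ge\delta d_\rho$ outside a negligible set.

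Choose $u,u'\in U$ and $\chi$ uniformly and independently, and put
\[x=(q-1)\,u'e\,w\,e_\chi e\,u=(q-1)\,u'(ee_{\bar\chi})\,w\,(e_\chi e)u.\]
Both bracketed factors have norm at most $(q-1)^{-1/2}$, so $\|x\|\le1$. Fix $\rho$ outside the negligible set, and let $\Pi$ be the orthogonal projection onto $S_\rho$. Averaging over $u$ and $\chi$ gives
\[\E[x\Pi x^*]=e\;\E_{u'}\big[u'w\,\Pi'\,(u'w)^{-1}\big]\,e,\qquad\text{where }\Pi'=\sum_{h\in T}h\,\E_u[u\Pi u^{-1}]\,h^{-1}.\]
The operator $\Pi'$ commutes with $B$ and has trace at least $\delta d_\rho$. By (\ref{eq:weights}) it satisfies $0\preceq\Pi'\preceq I$. Schur's lemma shows that its average over $G$-conjugation is at least $\delta I$. This average equals
\[\frac1{q^\nu+1}\Big(\Pi'+\sum_{u'\in U}u'w\,\Pi'\,(u'w)^{-1}\Big).\]
It follows that $\E[x\Pi x^*]\succeq(\delta-q^{-\nu})e\succeq(\delta/2)e$ for large $q$.

Take independent samples $x_1,x_2,\ldots$ of $x$. Let $\Lambda$ project onto the orthogonal complement of $x_1S_\rho+\cdots+x_{i-1}S_\rho$ in $eV_\rho$. The next sample increases the dimension of the sum by the rank of $\Lambda x_i\Pi$. Since $\|x_i\|\le1$, this rank is at least $\operatorname{tr}(\Lambda x_i\Pi x_i^*)$, whose expectation is at least $(\delta/2)\operatorname{tr}\Lambda$. So each sample shrinks the expected codimension by a factor $1-\delta/2$. After $O(\log q)$ samples, the expected sum of the codimensions over all these $\rho$ is less than one. Fix samples for which it is zero. The products $x_i\phi_j$ then satisfy (a).

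For (b), note that $H$ has $O(|G|/(q^2|H|))$ orbits on $G/ZT$, since $Z$ acts freely on the cosets outside $B$. An element of $e_H\C[G]e$ or of $e_H\C[G]e_\chi$ is stored by at most $q$ coefficients on one coset from each orbit. Right multiplications by $u'$, $w$ and $u$ only permute and scale these coefficients. Multiplication by $e_\chi$ or $e$ passes between the bases $(he)_{h\in T}$ and $(ze_\chi)_{z\in Z}$ on each coset. Up to scalings this is an FFT over $Z$. So multiplication by $x_i$, and then by $e_T$, costs $O(|G|\log q)$ over all inputs. Lemma \ref{lem:phi} does the rest.
\end{proof}

\subsubsection{Lifting to a $G$-DFT}

\begin{theorem}\label{thm:sr}
The groups ${}^2B_2(q)$ and ${}^2G_2(q)$ have cheap DFTs in $B$-adapted bases.
\end{theorem}
\begin{proof}
On $V_\rho^Z$ use the basis from Lemma \ref{lem:Nprob}. On $eV_\rho$ use a $U$-adapted basis, and translate it to the other summands of (\ref{eq:weights}). The translates of an irreducible $U$-block $\theta$ form the irreducible module $\Ind_U^B\theta$, so the resulting basis is $B$-adapted.

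Let $\mathcal Y$ consist of $e_Z$ and all $hy_i$ with $h\in T$. It has $O(q\log q)$ elements, all in $\C[G]e_Z$. Given $f$, FFTs on the cosets of $Z$ produce $fe_Z$ and all $fhe$. Lemma \ref{lem:cover}(b) with $H=1$ then produces $fy'$ for all $y'\in\mathcal Y$. These $O(q\log q)$ elements are $Z$-invariant on the right. Repeat the procedure on their left, now with $H=Z$. This is possible because left multiplication by $y^*$ is right multiplication by $y$ with group elements inverted and constants conjugated. We cheaply obtain
\[y^*fy'\in e_Z\C[G]e_Z\qquad(y,y'\in\mathcal Y).\]
Now $O(\log^2q)$ instances of the $Z$-problem give all the matrices $\rho(y^*fy')$.

Suppose that $\rho$ satisfies Lemma \ref{lem:cover}(a). Then $Y=(y_1|\cdots|y_l):(V_\rho^Z)^l\to eV_\rho$ has a right inverse $R_\rho$. The $(h,h')$ block of $\rho(f)$ in (\ref{eq:weights}) is
\[R_\rho^*\,\big(Y^*\rho(h^{-1}fh')Y\big)\,R_\rho,\]
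and the middle factor has been computed. The blocks involving $V_\rho^Z$ are obtained by omitting one or both outer factors. We have $\dim eV_\rho=O(q^{\nu-1})$ and $\dim V_\rho^Z\le d_\rho/q+c(G)^{1/2}=O(q^{\nu-1})$. Since $R_\rho$ does not depend on $h$ or $h'$, we apply $O(q)$ matrices of size $\lesssim q^{\nu-1}$, each to $\lesssim q^{\nu+1}$ vectors. This has type $(\nu-1,\nu+1)$. It is cheap because $7(\nu-1)^2\le(\nu+1)(2\nu+1)$ for $\nu=2,3$.

It remains to treat the negligible set. Decompose $f$ in the $(B,B)$-bimodule $\C[G]$, by Lemma \ref{lem:cells} with $N=1$. For each pair $(\sigma,\tau)$ we must apply an $n'\times n$ matrix to $m=d_\sigma d_\tau\le|B|$ vectors. Here $n=n_{\sigma\tau}$, and $n'\le n$ is the multiplicity in the negligible part, so $\sum n'm=O(|G|/q)$. Pairs with both members trivial on $Z$ are already covered by $\rho(e_Zfe_Z)$. In any other pair, one member is induced from $U$ and hence is a free $T$-module. Mackey's formula then gives $n\le1+m/(q-1)=O(m/q)$. Cut each matrix with $n'>0$ into $\lceil n/n'\rceil$ pieces of size at most $n'\times n'$. The result is a block step with
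\[\sum n_i^2\le2\sum nn'=O\Big(\sum n'm/q\Big)=O(|G|/q^2).\]
It too has type $(\nu-1,\nu+1)$, and is cheap.
\end{proof}

\subsection{Putting it together}\label{sec:together}

\begin{theorem}[main]\label{thm:main}
For every $\epsilon>0$ there is a constant $c_\epsilon$ such that every finite group $G$ has a generalized DFT computable with at most $c_\epsilon|G|^{29/28+\epsilon}$ operations.
\end{theorem}
\begin{proof}
By the classification, all but finitely many universal covers of nonabelian simple groups are treated in Propositions \ref{prop:easy} and \ref{prop:su3} and Theorems \ref{thm:par}, \ref{thm:2f4} and \ref{thm:sr}. Together with Corollary \ref{cor:aut}, these results verify the hypothesis of Theorem \ref{thm:qs}. So $\gamma_0\le\max\{1/28,5\gamma_0/8\}$, which forces $\gamma_0\le1/28$.
\end{proof}

A change of basis then gives the DFT in any prescribed basis with
\[O\Big(|G|^{29/28+\epsilon}+\sum_{\rho\in\irr(G)}d_\rho^{\,\omega+\epsilon}\Big)\]
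operations.

\section{Open problems}

Exponent one remains open. Our analysis meets the condition $7a^2\le bD$ with equality for $G_2(q)$ and ${}^2G_2(q)$, and several other families come close. With Theorem \ref{thm:rect}, any step that treats polynomially large blocks as arbitrary matrices loses a polynomial factor. Reaching exponent one along these lines would therefore require explicit factorizations of the blocks, such as the Weil representation provides for $SL_2(q)$. Do such factorizations exist for the cuspidal representations of the exceptional groups?

\end{document}
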